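\documentclass{article}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ind}{\operatorname{Ind}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Strong convergence for free-by-cyclic groups and $3$-manifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
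We prove that the regular representation of every finitely generated virtually free-by-cyclic group, and of every finitely generated $3$-manifold group, is a strong limit of unitary representations with finite image. The same holds for mapping tori of automorphisms of limit groups, and of homologically injective endomorphisms of free groups. The proof adapts the co-amenability argument that Fournier-Facio--Willett use for property FD. Separability is replaced by a quantitative statement, which we obtain in characteristic $p$.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Gamma$ be a countable group, and let $\lambda$ be its left regular representation. A sequence $(\pi_n)_n$ of finite-dimensional unitary representations of $\Gamma$ \emph{converges strongly} to $\lambda$ if
\[
\|\pi_n(a)\|\xrightarrow{n\to\infty}\|\lambda(a)\|\qquad\text{for all } a\in\C[\Gamma].
\]
The group is \emph{purely matricial field} (PMF) if such a sequence exists, and \emph{PFF} if the $\pi_n$ can moreover be chosen with finite image. The difficult half of the condition is the upper bound on $\|\pi_n(a)\|$. It excludes even one outlying eigenvalue, and this is what makes strong convergence useful for spectral gap problems \cite{HM}. See \cite{Mag} for a survey.

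Free groups are PMF by work of Haagerup--Thorbj{\o}rnsen \cite{HT} and Collins--Male \cite{CM}, and PFF by work of Bordenave--Collins \cite{BC}. Louder--Magee \cite{LM} extended the latter result to limit groups. Magee--Thomas \cite{MT} proved that virtually special groups are PMF, and Gao--Kunnawalkam Elayavalli--Manzoor--Patchell \cite{GKMP} recently improved this to PFF. Residual finiteness alone is not enough, since $SL(4,\Z)$ is not PMF \cite{MS1}.

These results cover only part of two basic classes: free-by-cyclic groups and $3$-manifold groups. Hyperbolic free-by-cyclic groups are virtually special \cite{HW,Agol}, but Gersten's group \cite{Ger} is not. Gao--Kunnawalkam Elayavalli--Mj \cite{GKM} prove that Gersten's group and some other families are PFF, and they single out polynomially growing monodromy as a plausible next case. Among $3$-manifolds, a closed graph manifold is virtually special only if it is non-positively curved \cite{Liu}. The purpose of this paper is to settle the problem for both classes.

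\subsubsection*{New examples of PFF groups}

\begin{theorem}\label{main}
A finitely generated group $\Gamma$ is PFF in each of the following cases.
\begin{enumerate}[(i)]
\item\label{m1} $\Gamma$ is virtually free-by-cyclic;
\item\label{m2} $\Gamma$ is the fundamental group of a connected manifold of dimension at most $3$;
\item\label{m3} $\Gamma=G\rtimes\Z$, where $G$ is a limit group;
\item\label{m4} $\Gamma$ is the mapping torus of an injective endomorphism of a finitely generated free group $F$ that is also injective on $H_1(F;\Z)$.
\end{enumerate}
\end{theorem}

\begin{proof}
See Corollary \ref{vfbc} for \eqref{m1}, Theorem \ref{manifold} for \eqref{m2}, Theorem \ref{limit} for \eqref{m3}, and Theorem \ref{endo} for \eqref{m4}.
\end{proof}

There is no assumption on the monodromy in \eqref{m1} or \eqref{m3}. To our knowledge, even the PMF property was open in this generality in all four cases. Case \eqref{m4} includes groups that are not linear (Example \ref{nonlinear}).

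\subsubsection*{From property FD to strong convergence}

Our starting point is the proof by Fournier-Facio--Willett \cite{FW} that the groups in \eqref{m1} and \eqref{m2} have property FD. Their scheme, which builds on Lubotzky--Shalom \cite{LuSh}, is to find a co-amenable subgroup and exhaust it by simpler subgroups that are well placed in the profinite topology. Approximations of the simpler subgroups then give approximations of the whole group.

Property FD asks for lower bounds on norms. A lower bound survives the addition of unknown summands, so one may extend a representation to a finite-index subgroup and then induce. An upper bound does not survive this. We therefore run the scheme with a relative property. A subgroup $H<\Gamma$ is \emph{finitely tempered in $\Gamma$} if there are finite-image representations \emph{of $\Gamma$} that asymptotically satisfy the upper bound on $\C[H]$. This property passes to directed unions, and from a co-amenable subgroup of $H$ to $H$. For the groups in Theorem \ref{main}, this reduces the problem to finitely generated free subgroups.

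The main difficulty already appears for $F\rtimes_\phi\Z$. A finite-image representation $\rho$ of $F$ has a finite orbit under $\phi$, and the sum over the orbit extends to the mapping torus. So we need \emph{every} twist $\rho\circ\phi^j$ to satisfy the upper bound. For a random permutation representation, the available bound on the length of the orbit is much too large for a union bound.

We avoid this by working with $p$-groups. A power of $\phi$ acts unipotently on $p$-group quotients, and a unipotent $d\times d$ matrix in characteristic $p$ has order at most $pd$. We use this twice. First, it gives a $\phi$-invariant finite quotient of $F$ with girth at least $cm$ and order $\exp(O(m^2))$. Second, it shows that $\phi$ has order $\exp(O(m^2))$ on the mod $p$ homology of the kernel. A moment estimate for random characters of the kernel tolerates losses of this size.

Several of the ingredients have a history. Unipotence mod $p$ is the usual tool for proving that mapping tori are virtually residually $p$, see for example \cite{AF}. Random signings of graphs were studied by Bilu--Linial \cite{BL}. Results close to our moment estimate, for graphs with few short cycles, are due to Mohanty--O'Donnell--Paredes \cite{MOP} and O'Donnell--Wu \cite{OW}, and our encoding of paths follows them and Bordenave \cite{Bor}. We combine it with the cancellation argument behind Haagerup's inequality \cite{Haa}. Taking powers to absorb polynomial losses is standard, compare \cite{MS2}. Other permanence results for strong convergence under extensions can be found in \cite{GKM}.

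\subsubsection*{Open questions}

Our proof of \eqref{m4} needs the endomorphism to be invertible on mod $p$ homology for some prime $p$. We were unable to remove this hypothesis.

\begin{question}
Is the mapping torus of every injective endomorphism of a finitely generated free group PFF?
\end{question}

Our bounds on orbits also use that only one automorphism acts.

\begin{question}
Is every semidirect product of two finitely generated free groups PMF?
\end{question}

\subsubsection*{Outline of the paper}

Section \ref{s:perm} introduces finitely tempered subgroups and their permanence properties. Section \ref{s:free} gives a criterion for a free subgroup to be finitely tempered. We verify the criterion for mapping tori in Section \ref{s:tori}, and treat $3$-manifolds in Section \ref{s:man}.

\section{Permanence properties}\label{s:perm}

In this section we adapt the co-amenability argument to upper bounds on norms. All groups are countable, and all representations are unitary.

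\subsection{Background and definitions}

We write $\pi\prec\sigma$ for weak containment, which means that $\|\pi(a)\|\le\|\sigma(a)\|$ for all $a$ in the group algebra. We use the following standard facts \cite[Appendices E and F]{BHV}.
\begin{itemize}
\item Weak containment is preserved by restriction, induction and tensor products.
\item If $K<H$ and $\sigma$ is a representation of $H$, then $\Ind_K^H(\sigma|_K)\cong\sigma\otimes\ell^2(H/K)$. In particular, $\sigma\otimes\lambda_H$ is a multiple of $\lambda_H$.
\item The restriction of $\lambda_\Gamma$ to a subgroup $H$ is a multiple of $\lambda_H$. Hence $\|\lambda(a)\|$ does not depend on the ambient group.
\end{itemize}
A subgroup $K<H$ is \emph{co-amenable} if $1\prec\ell^2(H/K)$. This holds if $K$ is normal with amenable quotient. A \emph{finite representation} is one with finite image, on a non-zero finite-dimensional space.

\begin{definition}
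A subgroup $H<\Gamma$ is \emph{finitely tempered in $\Gamma$} if for every finite set $\mathcal A\subset\C[H]$ and every $\epsilon>0$, there is a finite representation $\pi$ of $\Gamma$ with
\[
\|\pi(a)\|\le\|\lambda(a)\|+\epsilon\qquad\text{for all }a\in\mathcal A.
\]
\end{definition}

A sequence of finite representations $(\pi_n,V_n)$ maps $\Gamma$ to the unitary group of $\prod_n\mathcal B(V_n)/\bigoplus_n\mathcal B(V_n)$. Representing this $C^*$-algebra faithfully gives a representation $\sigma$ of $\Gamma$, which we call a \emph{limit representation}. It satisfies
\[
\|\sigma(a)\|=\limsup_{n}\|\pi_n(a)\|
\]
for all $a\in\C[\Gamma]$, and for all matrices $a$ over $\C[\Gamma]$. Hence, as far as norms are concerned, this construction commutes with tensoring by a fixed finite representation, and with inducing to a finite-index overgroup.

\begin{lemma}\label{limit rep}
A subgroup $H$ is finitely tempered in $\Gamma$ if and only if $\sigma|_H\prec\lambda_H$ for some limit representation $\sigma$ of $\Gamma$.
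\end{lemma}

\begin{proof}
The `if' direction follows from the norm formula. For the converse, enumerate the elements $a_1,a_2,\dots$ of $\Q(i)[H]$, and choose $\pi_n$ for $\mathcal A=\{a_1,\dots,a_n\}$ and $\epsilon=1/n$. Then $\|\sigma(a_i)\|\le\|\lambda(a_i)\|$ for all $i$. Both sides are continuous for the $\ell^1$-norm, so the inequality holds on $\C[H]$.
\end{proof}

\subsection{Co-amenable subgroups and directed unions}

\begin{proposition}\label{perm}
A subgroup $H<\Gamma$ is finitely tempered in $\Gamma$ in each of the following cases.
\begin{enumerate}[(i)]
\item\label{p1} $H$ is conjugate to a finitely tempered subgroup;
\item\label{p2} $H$ is a directed union of finitely tempered subgroups;
\item\label{p3} $H$ has a co-amenable subgroup $K$ that is finitely tempered in $\Gamma$;
\item\label{p4} there is a homomorphism $q$ from $\Gamma$ to a PFF group $Q$ such that $H\cap\ker q$ is amenable.
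\end{enumerate}
\end{proposition}

\begin{proof}
Parts \eqref{p1} and \eqref{p2} are immediate from the definition. For \eqref{p3}, choose a limit representation $\sigma$ with $\sigma|_K\prec\lambda_K$. Then
\[
\sigma|_H\prec\sigma|_H\otimes\ell^2(H/K)\cong\Ind_K^H(\sigma|_K)\prec\Ind_K^H\lambda_K\cong\lambda_H.
\]
For \eqref{p4}, pulling back a strongly convergent sequence gives a limit representation with the same norms as $\lambda_Q\circ q$. The restriction of $\lambda_Q\circ q$ to $H$ is a multiple of $\ell^2(H/(H\cap\ker q))$. This is weakly contained in $\lambda_H$, because $H\cap\ker q$ is amenable.
\end{proof}

\begin{theorem}\label{pff}
A group $\Gamma$ is PFF if and only if it is residually finite and finitely tempered in itself.
\end{theorem}

\begin{proof}
Suppose that $(\pi_n)_n$ witnesses PFF. Clearly $\Gamma$ is finitely tempered in itself. For $g\neq1$ we have $\|\pi_n(g-1)\|\to\|\lambda(g-1)\|>0$, so $\Gamma$ is residually finite.

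Conversely, let $(\pi_n)_n$ have a limit representation $\sigma\prec\lambda$. Choose finite quotients $Q_m$ of $\Gamma$ such that each $g\ne1$ survives in all but finitely many of them. We have $\sigma\otimes\ell^2(Q_m)\prec\lambda$ for each $m$. As in Lemma \ref{limit rep}, we can therefore choose $n(m)$ so that the representations $\pi'_m:=\pi_{n(m)}\otimes\ell^2(Q_m)$ satisfy $\limsup_m\|\pi'_m(a)\|\le\|\lambda(a)\|$ for all $a$.

For $g\neq 1$, the trace of $\pi_m'(g)$ is eventually zero. So the normalized traces of the $\pi_m'$ converge to the canonical trace $\tau$ of $\C[\Gamma]$, and
\[
\liminf_m\|\pi'_m(a)\|\ge\tau((a^*a)^k)^{1/2k}
\]
for all $k$. The right hand side tends to $\|\lambda(a)\|$ as $k\to\infty$.
\end{proof}

The next statement is well known.

\begin{corollary}\label{virtual}
Subgroups and finite-index overgroups of PFF groups are PFF.
\end{corollary}

\begin{proof}
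Restrict, respectively induce, a strongly convergent sequence, and apply Theorem \ref{pff}.
\end{proof}

\emph{Linnell's class $\mathcal C$} is the smallest class of groups that contains the free groups, and is closed under directed unions and under extensions with elementary amenable quotient.

\begin{corollary}\label{class C}
Let $\Gamma\in\mathcal C$ be residually finite. If every finitely generated free subgroup of $\Gamma$ is finitely tempered in $\Gamma$, then $\Gamma$ is PFF.
\end{corollary}

\begin{proof}
Consider the class of groups $H$ such that every subgroup of $\Gamma$ isomorphic to $H$ is finitely tempered in $\Gamma$. By Proposition \ref{perm}\eqref{p2} and \eqref{p3}, it contains the free groups and is closed under both operations. So it contains $\Gamma$, and Theorem \ref{pff} applies.
\end{proof}

\section{A criterion for free subgroups}\label{s:free}

In this section, $p$ is a prime and $F$ is a finitely generated free group with a fixed basis. For a group $H$, we write
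\[
V(H):=[H,H]H^p,\qquad\text{so that}\qquad H/V(H)=H_1(H;\Fp).
\]
A normal subgroup of $F$ has \emph{girth at least $g$} if its non-trivial elements all have length at least $g$. Logarithms are natural.

\begin{theorem}\label{criterion}
Let $F$ be a subgroup of $\Gamma$. Suppose that for each $m$ we are given a normal subgroup $F_m\lhd F$ of girth at least $g_m\in\mathbb N$, and a non-empty finite family $\Pi_m$ of finite representations of $\Gamma$, all of dimension $D_m$. Assume that:
\begin{enumerate}[(a)]
\item\label{c1} $\sum_{\pi\in\Pi_m}\Tr\pi(w)=0$ for all $w\in F\setminus V(F_m)$;
\item\label{c2} $g_m\to\infty$ and $(\log\log(D_m+2))^2/g_m\to0$.
\end{enumerate}
Then $F$ is finitely tempered in $\Gamma$.
\end{theorem}

The proof uses the moment method. We first need to count paths.

\subsection{Paths in graphs of large girth}

The \emph{shape} of a path $(v_0,\dots,v_\ell)$ in a simple graph is the sequence obtained by renaming its vertices $0,1,2,\dots$ in order of first appearance. The shape determines which steps cross the same edge, and whether they do so in the same direction.

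\begin{lemma}\label{rank}
Let $h\ge2$, and let $Z$ be a finite graph with $E\le L$ edges and girth greater than $2h$. Set $\delta:=L^{1/(h-1)}-1$. Then $Z$ can be made into a forest by deleting at most $\delta E$ edges.
\end{lemma}

\begin{proof}
We induct on $E$. Let $v$ be a non-isolated vertex, let $B_j$ be the set of vertices at distance at most $j$ from $v$, and let $e_j$ be the number of edges incident to $B_{j-1}$. For $1\le j\le h$ these edges form a tree with vertex set $B_j$, by the girth assumption. Since $e_1\ge1$ and $e_h\le(1+\delta)^{h-1}$, there is $j\in\{1,\dots,h-1\}$ with $e_{j+1}\le(1+\delta)e_j$.

Delete the edges that are incident to $B_j$ but not to $B_{j-1}$. There are at most $\delta e_j$ of them, and afterwards $B_j$ spans a component that is a tree. Apply the inductive hypothesis to the rest of the graph, which has at most $E-e_j$ edges.
\end{proof}

\begin{lemma}\label{shapes}
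Let $L\ge8$, $g\ge4\log L$ and $\ell\le L$. The non-backtracking paths of length $\ell$ in graphs of girth at least $g$ have at most
\[
S(L,g):=\exp\big(120L(\log L)^2/g\big)
\]
different shapes.
\end{lemma}

\begin{proof}
Set $h:=\lfloor(g-1)/2\rfloor$. Then $2h<g$, and $h-1\ge g/4$ because $g\geq 8$. Call the step from $v_{s-1}$ to $v_s$
\begin{itemize}
\item \emph{fresh} if $v_s$ has not been visited before;
\item \emph{closing} if $v_s$ has been visited before, but the edge has not been used;
\item \emph{old} if the edge has been used before.
\end{itemize}
The number $\beta$ of closing steps is the first Betti number of the subgraph traced out by the path. Lemma \ref{rank} gives
\[
\beta\le L\big(e^{4\log L/g}-1\big)\le 8L\log L/g.
\]
The first step is fresh. Since the path does not backtrack, an old step cannot follow a fresh one. So every maximal run of old steps is immediately preceded by a closing step, and there are at most $\beta$ such runs.

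\emph{Mark} a time $s$ if step $s$ is closing, or is the last step of a maximal run of old steps, or is old with $s$ divisible by $h$. The number of marked times is at most
\[
2\beta+L/h\le N:=20L\log L/g.
\]
For each marked time $s$, record $s$, the name of $v_s$, and whether step $s$ is closing or old.

This record determines the shape. Indeed, suppose that the shape is known up to a time $s'$ which is marked or zero, and let $s$ be the next marked time. If step $s$ is closing, then all steps strictly between $s'$ and $s$ are fresh, so their names are known. If step $s$ is old, then steps $s'+1,\dots,s$ are all old, and $s-s'\le h$. They form a non-backtracking path of length at most $h$ between two known vertices of the subgraph traced so far. Such a path is unique, because $2h<g$. After the last marked time all steps are fresh.

The number of possible records is at most $(1+2L(L+1))^N\le L^{6N}=S(L,g)$.
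\end{proof}

\subsection{A moment estimate}

We use the following form of the Cauchy--Schwarz inequality, compare \cite{Fin}.

\begin{lemma}\label{cs}
Let $f_1,\dots,f_k$ be non-negative functions, each depending on some of the variables $x_1,\dots,x_n$, which range over a finite set. Suppose that each variable occurs in at least two of the functions. Then
\[
\sum_{x_1,\dots,x_n}\ \prod_{i=1}^k f_i\ \le\ \prod_{i=1}^k\|f_i\|_2,
\]
where $\|f_i\|_2$ is the $\ell^2$-norm with respect to the variables that occur in $f_i$.
\end{lemma}

\begin{proof}
Let $J$ index the functions in which $x_n$ occurs. Apply Cauchy--Schwarz to two of them, and bound the others by their maximum over $x_n$. This gives
\[
\sum_{x_n}\prod_{i\in J}f_i\le\prod_{i\in J}\Big(\sum_{x_n}f_i^2\Big)^{1/2}.
\]
Replace each $f_i$ with $i\in J$ by the corresponding factor on the right, which has the same $\ell^2$-norm, and induct on $n$.
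\end{proof}

\begin{proposition}\label{moment}
Let $F_0\lhd F$ have girth at least $g$, and let $b\in\C[F]$ be supported on words of length at most $R<g$. Let $k\geq1$, and suppose that $L:=kR$ satisfies $L\ge8$ and $g\ge4\log L$. Then the coefficients of $b^k$ satisfy
\[
\sum_{w\in V(F_0)}|b^k(w)|\le(R+1)^{2k}\,S(L,g)\,\|b\|_2^k.
\]
\end{proposition}

\begin{proof}
The left hand side is at most $\sum\prod_i|b(w_i)|$, where the sum is over tuples $(w_1,\dots,w_k)$ of reduced words of length at most $R$ whose product $w$ lies in $V(F_0)$. We sort these tuples into types.

Reduce the product from left to right. Let $c_i$ be the number of letters of $w_i$ that cancel against the reduced form of $w_1\cdots w_{i-1}$. The numbers $|w_i|$ and $c_i$ determine which positions in the concatenation $w_1\cdots w_k$ cancel, and how they are paired. The two positions in a pair belong to different words.

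The remaining positions spell the reduced word $w$. It traces a closed non-backtracking path from the identity in the Cayley graph $Y$ of $F/F_0$. Since $w\in V(F_0)$, this path is zero in $H_1(Y;\Fp)$. Hence no edge is crossed exactly once. The remaining positions of a single $w_i$ give a subpath of length at most $R<g$, so they cross distinct edges.

The \emph{type} of the tuple consists of the numbers $|w_i|$ and $c_i$, together with the shape of this path. By Lemma \ref{shapes}, there are at most $(R+1)^{2k}S(L,g)$ types.

Fix a type that occurs. It partitions the positions into classes: the cancelling pairs, and the sets of remaining positions that cross a common edge. Each class has at least two elements, and contains at most one position of each $w_i$. Any two letters in a class are equal or mutually inverse, and the type determines which. So a tuple of this type is determined by one letter $x_C$ for each class $C$.

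The string $w_i$ is an injective function of those variables $x_C$ for which $C$ meets it. Let $f_i$ be $|b(w_i)|$ if this string is reduced, and zero otherwise. Then $\|f_i\|_2\le\|b\|_2$, and each variable occurs in at least two of the $f_i$. By Lemma \ref{cs}, the tuples of this type contribute at most $\|b\|_2^k$.
\end{proof}

\subsection{Proof of the criterion}

\begin{proof}[Proof of Theorem \ref{criterion}]
Let $\mathcal A\subset\C[F]\setminus\{0\}$ be finite, and supported on words of length at most $R_0$, where $R_0\geq 1$. Let $\epsilon>0$. Fix $j$ so large that $R:=2jR_0$ satisfies
\[
\big(e^3(R+1)^2\big)^{1/2j}\le1+\epsilon.
\]
Set $k:=\lceil\log D_m\rceil+g_m$ and $L:=kR$. By \eqref{c2}, $(\log L)^2/g_m\to0$. So for large $m$, the numerical hypotheses of Proposition \ref{moment} hold, and $S(L,g_m)\le e^k$. Also $D_m\le e^k$.

For $a\in\mathcal A$, put $b:=(a^*a)^j$. Then $b$ is supported on words of length at most $R$, and $\|b\|_2\le\|\lambda(b)\|=\|\lambda(a)\|^{2j}$. Write $\mathbb E$ for the average over $\pi\in\Pi_m$. The operator $\pi(b)$ is positive, so \eqref{c1} and Proposition \ref{moment} give
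\begin{align*}
\mathbb E\,\|\pi(a)\|^{2jk}\le\mathbb E\,\Tr\pi(b^k)
&\le D_m\sum_{w\in V(F_m)}|b^k(w)|\\
&\le\big(e^2(R+1)^2\|\lambda(a)\|^{2j}\big)^k.
\end{align*}
By Markov's inequality and the choice of $j$, the proportion of $\pi\in\Pi_m$ with $\|\pi(a)\|>(1+\epsilon)\|\lambda(a)\|$ is at most $e^{-k}$. For large $m$ we have $|\mathcal A|e^{-k}<1$. So some $\pi\in\Pi_m$ satisfies $\|\pi(a)\|\le(1+\epsilon)\|\lambda(a)\|$ for all $a\in\mathcal A$.
\end{proof}

\section{Mapping tori}\label{s:tori}

In this section we construct the families required by Theorem \ref{criterion}. The \emph{mapping torus} of an injective endomorphism $\phi$ of a group $G$ is
\[
G*_\phi:=\langle G,t\mid t^{-1}gt=\phi(g)\text{ for all }g\in G\rangle.
\]
It contains $G$, and equals $G\rtimes\Z$ if $\phi$ is an automorphism.

\subsection{Short orbits in characteristic $p$}

The next proposition takes the place of the separability hypothesis in \cite{LuSh,FW}.

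\begin{proposition}\label{key}
Let $G$ be finitely generated, let $\phi$ be an injective endomorphism of $G$, and let $F<G$ be a finitely generated free subgroup. Suppose that there are a prime $p$ and a finite-index normal subgroup $G_1\lhd G$ such that:
\begin{enumerate}[(a)]
\item $\phi(G_1)\subseteq G_1$, and $\phi$ induces an automorphism of the finite group $G/V(G_1)$;
\item there is a homomorphism $r\colon G_1\to F$ that is the identity on $F\cap G_1$.
\end{enumerate}
Then $F$ is finitely tempered in $G*_\phi$.
\end{proposition}

\begin{proof}
Let $m\ge2$ be an integer. All implied constants below are independent of $m$.

\medskip\noindent\emph{Step 1: quotients of $F$ with large girth.}
Let $U^+$ and $U^-$ be the groups of upper and lower unitriangular $2\times2$ matrices with off-diagonal entry in $s\Fp[s]$. Non-trivial elements of $U^+$ send column vectors $(x,y)$ with $\deg x<\deg y$ to vectors with $\deg x>\deg y$, and those of $U^-$ do the reverse. By ping-pong, these groups generate $U^+*U^-$. The kernel of $U^+*U^-\to U^+\times U^-$ is free of infinite rank. So there is an embedding $\iota\colon F\to SL(2,\Fp[s])$ whose values are all congruent to $1$ modulo $s$.

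The entries of $\iota(w)$ have degree at most $C|w|$ for some constant $C$. Reducing modulo $s^m$ gives a homomorphism
\[
\iota_m\colon F\to P_m:=1+sM_2\big(\Fp[s]/(s^m)\big).
\]
Here $P_m$ is a $p$-group of order less than $p^{4m}$. The kernel $F_m$ of $\iota_m$ has girth at least $g_m:=\lceil m/C\rceil$.

\medskip\noindent\emph{Step 2: an invariant subgroup of controlled index.}
Let $\nu$ be the order of $\phi$ on $G/V(G_1)$, and put $\psi:=\phi^\nu$. Extend $\psi$ linearly to $\Fp[G_1]$, and let $I$ be the augmentation ideal of this algebra. Since $I/I^2\cong G_1/V(G_1)$, we have $(\psi-1)I\subseteq I^2$. The identity
\[
\psi(xy)-xy=(\psi(x)-x)\psi(y)+x(\psi(y)-y)
\]
then gives $(\psi-1)I^j\subseteq I^{j+1}$ for all $j\geq 0$.

Let $N$ be the power of $p$ with $m\le N<pm$. As we are in characteristic $p$, the operator $\psi^N-1$ equals $(\psi-1)^N$, so its image lies in $I^m$. Every homomorphism $\rho\colon G_1\to P_m$ extends to an algebra homomorphism that vanishes on $I^m$. Therefore
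\begin{equation}\label{period}
\rho\circ\phi^{\nu N}=\rho\qquad\text{for every homomorphism }\rho\colon G_1\to P_m.
\end{equation}
For $g\in G$, define $\rho_g\colon G_1\to P_m$ by $\rho_g(x):=\iota_m(r(gxg^{-1}))$, and set
\[
G_0:=\bigcap_{g\in G,\ j\ge0}\ker\big(\rho_g\circ\phi^j\colon G_1\to P_m\big).
\]
This subgroup is normal in $G$, and satisfies $\phi(G_0)\subseteq G_0$ and $r(G_0)\subseteq F_m$. By \eqref{period}, the kernel of $\rho_g\circ\phi^j$ depends only on the coset $G_1g$ and on $j$ modulo $\nu N$. So $G_1/G_0$ embeds in a product of $[G:G_1]\nu N$ copies of $P_m$. It is thus a $p$-group, and
\begin{equation}\label{index}
\log[G:G_0]=O(m^2).
\end{equation}

\medskip\noindent\emph{Step 3: the action on homology.}
Put $\bar G:=G/V(G_0)$ and $A:=G_0/V(G_0)$. The dimension $d$ of the $\Fp$-vector space $A$ is at most the number of generators of $G_0$, so $d=O([G:G_0])$.

The group $G_1/V(G_0)$ is a finite $p$-group with Frattini quotient $G_1/V(G_1)$, and $\psi$ induces the identity on that quotient. By Burnside's theorem on automorphisms of $p$-groups, $\psi$ induces an automorphism of $G_1/V(G_0)$ of $p$-power order. It also induces the identity on $G/G_1$. Hence $\phi$ induces an automorphism of $\bar G$, and we obtain a homomorphism
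\[
G*_\phi\to\bar\Gamma:=\bar G\rtimes\langle t\rangle.
\]

The action of $\psi$ on $A$ has $p$-power order, so $(\psi-1)^d=0$ on $A$. Its order is therefore at most $p(d+1)$. So some integer $e$ with $1\le e\le\nu p(d+1)$ is such that $t^e$ centralizes $A$. The subgroup $A\times\langle t^e\rangle$ has index $D_m:=e[G:G_0]$ in $\bar\Gamma$. By \eqref{index},
\begin{equation}\label{dim}
\log D_m=O(m^2).
\end{equation}

\medskip\noindent\emph{Step 4: the representations.}
Extend each character $\theta\colon A\to S^1$ to $A\times\langle t^e\rangle$ by $\theta(t^e)=1$. Induce to $\bar\Gamma$, and pull back to $G*_\phi$. This gives a finite representation $\pi_\theta$ of dimension $D_m$. Let $\Pi_m$ be the family of all the $\pi_\theta$.

Let $w\in G\setminus V(G_0)$, and let $\bar w\neq1$ be its image in $\bar G$. If $\bar w\notin A$, then no conjugate of $\bar w$ lies in $A\times\langle t^e\rangle$, so $\Tr\pi_\theta(w)=0$. If $\bar w\in A$, then $\Tr\pi_\theta(w)$ is the sum of the values of $\theta$ at $D_m$ conjugates of $\bar w$. These conjugates are non-trivial elements of $A$, and do not depend on $\theta$. In both cases,
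\[
\sum_\theta\Tr\pi_\theta(w)=0.
\]
On the other hand, if $w\in F\cap V(G_0)$, then $w=r(w)\in V(r(G_0))\subseteq V(F_m)$. This proves condition \eqref{c1} of Theorem \ref{criterion}. Condition \eqref{c2} follows from \eqref{dim} and $g_m\ge m/C$.
\end{proof}

\subsection{Free-by-cyclic groups}

\begin{theorem}\label{endo}
Let $\phi$ be an injective endomorphism of a finitely generated free group $F$, and suppose that $\phi$ is injective on $H_1(F;\Z)$. Then $F*_\phi$ is PFF.
\end{theorem}

\begin{proof}
Choose a prime $p$ that does not divide the determinant of $\phi$ on $H_1(F;\Z)$. Proposition \ref{key}, with $G=G_1=F$ and $r$ the identity, shows that $F$ is finitely tempered in $\Gamma:=F*_\phi$. The increasing union $\bigcup_nt^nFt^{-n}$ is normal in $\Gamma$ with quotient $\Z$. So $\Gamma$ is finitely tempered in itself, by Proposition \ref{perm}\eqref{p1}--\eqref{p3}. Mapping tori of injective endomorphisms of finitely generated free groups are residually finite \cite{BS}, so Theorem \ref{pff} applies.
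\end{proof}

We do not require the free kernel of a free-by-cyclic group to be finitely generated.

\begin{corollary}\label{vfbc}
Every finitely generated virtually free-by-cyclic group is PFF.
\end{corollary}

\begin{proof}
By a theorem of Linton \cite[Theorem 1.2]{Lin}, a finitely generated free-by-cyclic group embeds in a group $F\rtimes\Z$ with $F$ free of finite rank. Apply Theorem \ref{endo} and Corollary \ref{virtual}.
\end{proof}

\begin{example}\label{nonlinear}
The one-relator group $\langle a,t\mid t^{-2}at^2=a^2\rangle$ is not linear \cite{DS}. It is the mapping torus of the endomorphism $a\mapsto b$, $b\mapsto a^2$ of the free group on $a$ and $b$. This has determinant $-2$ on homology, so the group is PFF.
\end{example}

\subsection{Limit groups}

A \emph{limit group} is a finitely generated fully residually free group. Examples are finitely generated free groups, fundamental groups of closed orientable surfaces, and finite free products of these.

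\begin{theorem}\label{limit}
If $G$ is a limit group, then every semidirect product $\Gamma=G\rtimes\Z$ is PFF.
\end{theorem}

\begin{proof}
Let $F<G$ be finitely generated and free. By Wilton's theorem \cite{Wil}, $F$ is a retract of a finite-index subgroup $G'<G$. Choose a finite-index characteristic subgroup $G_1$ of $G$ contained in $G'$, and let $r$ be the restriction of the retraction to $G_1$. Proposition \ref{key}, with $p=2$, shows that $F$ is finitely tempered in $\Gamma$.

By Kochloukova's theorem \cite{Koc}, $G$ has a free normal subgroup $K$ with nilpotent quotient. Proposition \ref{perm}\eqref{p2} and \eqref{p3} show in turn that $K$, $G$ and $\Gamma$ are finitely tempered in $\Gamma$. Finally, $G$ is finitely generated and residually finite, so $\Gamma$ is residually finite by Malcev's theorem on split extensions. We conclude by Theorem \ref{pff}.
\end{proof}

\begin{remark}
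For automorphisms we can take $p=2$, and then each $\pi_\theta$ acts by signed permutation matrices. This form is preserved by restriction, induction and tensoring with $\ell^2(Q_m)$. So in Corollary \ref{vfbc} and Theorem \ref{limit}, the strongly convergent representations can be chosen to act by signed permutation matrices.
\end{remark}

\section{Low-dimensional manifolds}\label{s:man}

\begin{theorem}\label{manifold}
If the fundamental group of a connected manifold of dimension at most $3$ is finitely generated, then it is PFF.
\end{theorem}

The reduction to closed graph manifolds follows \cite{FW}. It uses the results below, where \eqref{k1}--\eqref{k3} are Theorem 1.4, Proposition 2.2 and Theorem 1.1 of \cite{KiLi}.

\begin{theorem}[Kielak--Linton]\label{kl}
Let $\Gamma$ be a finitely generated fundamental group of a connected $3$-manifold.
\begin{enumerate}[(i)]
\item\label{k1} $\Gamma$ belongs to Linnell's class $\mathcal C$.
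\item\label{k2} A finite-index subgroup of $\Gamma$ is the free product of a finitely generated free group and finitely many fundamental groups of compact aspherical $3$-manifolds.
\item\label{k3} If $\Gamma$ has rational cohomological dimension less than $3$, then it is virtually free-by-cyclic. \qed
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite{GKMP}}]\label{free prod}
If $G$ and $H$ are PFF and one of them is exact, then $G*H$ is PFF. \qed
\end{theorem}

We count Seifert fibered manifolds and manifolds covered by torus bundles as graph manifolds. The following case needs a further argument, which we postpone.

\begin{proposition}\label{graph}
The fundamental group of a closed aspherical graph manifold is PFF.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{manifold}]
After taking a product with a Euclidean space, we may assume that the dimension is $3$. Groups in $\mathcal C$ are exact, because free groups and amenable groups are exact, and exactness is preserved by directed unions and extensions \cite{KW}. By Theorems \ref{kl} and \ref{free prod} and Corollary \ref{virtual}, it therefore suffices to treat a compact aspherical $3$-manifold $M$.

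If $M$ has boundary, then $\pi_1(M)$ has cohomological dimension at most $2$, so Theorem \ref{kl}\eqref{k3} and Corollary \ref{vfbc} apply. If $M$ is closed and is not a graph manifold, then a finite cover of $M$ fibers over the circle with closed orientable fiber \cite{Agol,PW,Wise}. In this case Theorem \ref{limit} and Corollary \ref{virtual} apply. The remaining case is Proposition \ref{graph}.
\end{proof}

\subsection*{Closed graph manifolds}

Let $M$ be a closed aspherical graph manifold, and let $\Gamma:=\pi_1(M)$. This group is residually finite \cite{Hem}. By Corollary \ref{virtual}, we may replace $M$ by a finite cover whenever convenient.

\subsubsection*{Geometric cases}

If $M$ is a torus bundle, then $\Gamma$ is amenable. If $M$ is Seifert fibered, then after passing to a finite cover, $\Gamma$ maps onto a closed orientable surface group with kernel $\Z$. In both cases $\Gamma$ maps to a PFF group with amenable kernel. So it is PFF, by Proposition \ref{perm}\eqref{p4} and Theorem \ref{pff}.

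In all other cases, we can pass to a finite cover that is cut by a non-empty family of incompressible tori into pieces $\Sigma\times S^1$, where each $\Sigma$ is a compact orientable surface of genus at least $2$ \cite{KaLe}. We assume from now on that $M$ has this form. Then $\Gamma$ is the fundamental group of a finite graph of groups with edge groups $\Z^2$. Let $\mathcal T$ be its Bass--Serre tree.

Each vertex group has the form $\Phi\times\Z$, where $\Phi=\pi_1(\Sigma)$ is free. The incident edge groups are $\langle c_j\rangle\times\Z$, where the $c_j$ represent the boundary curves of $\Sigma$. So the edges of $\mathcal T$ at the corresponding vertex are indexed by $\bigsqcup_j\Phi/\langle c_j\rangle$. We call an element of $\Phi$ \emph{peripheral} if it is conjugate to a non-trivial power of some $c_j$.

\subsubsection*{Quotients with finite edge groups}

We use quotients of the kind that appear in Hempel's proof of residual finiteness \cite{Hem}. For $n\ge2$, let $N_n\lhd\Phi$ be the normal closure of the elements $c_j^n$. Then $\Phi/N_n$ is a cocompact Fuchsian group, in which each $c_j$ has order $n$. Hence the image of an edge group $T\cong\Z^2$ in $(\Phi/N_n)\times\Z/n$ is $T/nT$, from whichever side we look at it.

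These quotients therefore form a graph of groups. Let $\Gamma_n$ be its fundamental group and $\mathcal T_n$ its Bass--Serre tree. There is a homomorphism $q_n\colon\Gamma\to\Gamma_n$ and an equivariant map $\mathcal T\to\mathcal T_n$. On the edges at a vertex, this map is the projection $\Phi/\langle c_j\rangle\to\Phi/N_n\langle c_j\rangle$.

\begin{lemma}\label{filling}
The group $\Gamma_n$ is PFF.
\end{lemma}

\begin{proof}
The vertex groups are residually finite and the edge groups are finite, so $\Gamma_n$ is residually finite. It has finitely many conjugacy classes of finite subgroups, so it has a torsion-free subgroup $\Delta$ of finite index. The edge stabilizers of $\Delta$ in $\mathcal T_n$ are trivial, and its vertex stabilizers are closed orientable surface groups. So $\Delta$ is a finite free product of such groups and a finitely generated free group, hence a limit group. It is PFF by \cite{LM}, or by Theorem \ref{limit}.
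\end{proof}

\begin{lemma}\label{small canc}
Let $E<\Phi$ be a finitely generated subgroup without peripheral elements, and let $X\subset\Phi$ be finite. For all large $n$ and all $j$,
\[
X^{-1}EX\cap N_n\langle c_j\rangle\subseteq\langle c_j\rangle.
\]
\end{lemma}

\begin{proof}
Fix a basis of $\Phi$. Conjugating the $c_j$ and changing $X$ accordingly, we may assume that the $c_j$ are cyclically reduced. Call a word \emph{$c_i$-periodic} if it is a subword of a power of $c_i^{\pm1}$.

The elements $c_i^{\pm1}$ are not proper powers, and are pairwise non-conjugate. So the pieces of the relators $c_i^n$ have length bounded independently of $n$. For the same reason, there is a bound $B$ on the length of words that are both $c_i$-periodic and $c_j$-periodic with $i\ne j$. For large $n$ the relators satisfy $C'(1/12)$. By Greendlinger's lemma \cite[Theorem V.4.4]{LySc}, every non-trivial reduced word in $N_n$ then has a $c_i$-periodic subword of length greater than $\frac34n|c_i|$, for some $i$.

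Reduced words in $E$ are read along loops in a finite graph, the Stallings graph of $E$. A long enough $c_i$-periodic path in this graph contains a closed subpath labelled by a non-trivial power of $c_i$. This would give a peripheral element of $E$. So after increasing $B$, no reduced word in $X^{-1}EX$ has a $c_i$-periodic subword longer than $B$.

Now let $u\in X^{-1}EX\cap N_n\langle c_j\rangle$. Then $uc_j^k\in N_n$ for some $k$ with $|k|\le n/2$. The reduced form of $uc_j^k$ is a prefix of $u$ followed by a suffix of $c_j^k$. Its $c_i$-periodic subwords therefore have length at most $B+\max\{B,\frac12n|c_i|\}$. For large $n$, independently of $u$, this is less than $\frac34n|c_i|$. Hence $uc_j^k=1$.
\end{proof}

\begin{lemma}\label{embed}
Let $E<\Gamma$ be finitely generated, and suppose that it acts on $\mathcal T$ with trivial edge stabilizers. Then $q_n$ is injective on $E$ for all large $n$.
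\end{lemma}

\begin{proof}
Choose an $E$-invariant subtree $\mathcal S\subseteq\mathcal T$ that contains an edge and has finite quotient. Let $v$ be a vertex of $\mathcal S$, and identify its stabilizer in $\Gamma$ with $\Phi\times\Z$. The stabilizer $E_v$ is a free factor of $E$, so it is finitely generated. Its projection $\bar E_v$ to $\Phi$ has no peripheral elements, since a preimage of one would fix an edge.

The edges of $\mathcal S$ at $v$ fall into finitely many $E_v$-orbits. So they all have the form $fx\langle c_j\rangle$, with $f\in\bar E_v$ and $x$ in a finite set $X$. If $fx\langle c_j\rangle$ and $f'x'\langle c_j\rangle$ have the same image in $\mathcal T_n$, then $x'^{-1}f'^{-1}fx\in N_n\langle c_j\rangle$. For large $n$, Lemma \ref{small canc} shows that the two edges are equal.

There are finitely many orbits of vertices in $\mathcal S$. So for large $n$ the map $\mathcal S\to\mathcal T_n$ is locally injective, and hence injective, as both graphs are trees. An element of $E\cap\ker q_n$ acts trivially on $\mathcal T_n$, so it fixes $\mathcal S$ pointwise. It then fixes an edge, and is trivial.
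\end{proof}

\subsubsection*{End of the proof}

A free subgroup may meet the edge groups. We remove these intersections by passing to a co-amenable subgroup.

\begin{lemma}\label{lcs}
Let $F<\Gamma$ be a finitely generated free subgroup. Then some term $\gamma_d(F)$ of its lower central series acts on $\mathcal T$ with trivial edge stabilizers.
\end{lemma}

\begin{proof}
Choose an $F$-invariant subtree $\mathcal S$ with finite quotient. The edge stabilizers in $F$ are free and abelian, hence cyclic. Since $F$ is finitely generated, it follows that the stabilizers $F_v$ of the vertices of $\mathcal S$ are finitely generated.

Fix such a vertex $v$, so that $F_v<\Phi\times\Z$. If $F_v$ meets the factor $\Z$ non-trivially, then it is a free group with non-trivial center, so it is cyclic. Otherwise it projects injectively to $\Phi$. The non-trivial intersections of its image with conjugates of the $\langle c_j\rangle$ then fall into finitely many conjugacy classes, as one sees from the Stallings graph. In both cases, the stabilizers of the edges of $\mathcal T$ at $v$ are conjugate in $F_v$ into finitely many cyclic subgroups.

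An element of $F$ that fixes an edge of $\mathcal T$ also fixes the geodesic from that edge to $\mathcal S$. So it fixes an edge incident to $\mathcal S$. Hence there are non-trivial elements $f_1,\dots,f_l\in F$ such that every edge stabilizer in $F$ is conjugate into some $\langle f_i\rangle$, or is trivial. By Magnus' theorem, the subgroups $\gamma_d(F)$ intersect trivially, and the quotients $F/\gamma_d(F)$ are torsion-free. So for large $d$, the normal subgroup $\gamma_d(F)$ meets each $\langle f_i\rangle$ trivially.
\end{proof}

\begin{proof}[Proof of Proposition \ref{graph}]
Let $F<\Gamma$ be finitely generated and free, and choose $d$ as in Lemma \ref{lcs}. By Lemmas \ref{embed} and \ref{filling}, each finitely generated subgroup of $\gamma_d(F)$ maps injectively to a PFF quotient of $\Gamma$. So it is finitely tempered in $\Gamma$, by Proposition \ref{perm}\eqref{p4}. Parts \eqref{p2} and \eqref{p3} of that proposition then show that $\gamma_d(F)$ and $F$ are finitely tempered in $\Gamma$. Since $\Gamma$ is residually finite and belongs to $\mathcal C$, it is PFF by Corollary \ref{class C}.
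\end{proof}

\end{document}
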